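\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[proposition]{Question}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\ve}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Dense orbits for the 2D Euler equations with integrable vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
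We prove that the orbit of a Baire-generic vorticity $\omega_0\in L^1(\TT^2)$ under the 2D Euler equations is dense, in the $L^1$ norm, in the set of all rearrangements of $\omega_0$. The generic solution is therefore mixed and unmixed infinitely often, to any accuracy. This proves the $L^1$ version of \v{S}ver\'ak's conjecture on generic loss of compactness, and disproves the $L^1$ version of Shnirelman's conjecture on weak limit sets. The underlying statement concerns smooth, unforced solutions: they connect any two equimeasurable vorticities, up to an arbitrarily small $L^1$ error, in every sufficiently long time. The proof rests on a shadowing lemma which is uniform in time. In it, a single fast vortex dipole, scattering off many weak vortices, does the work of a prescribed external force.
\end{abstract}

\section{Introduction}
We study the 2D Euler equations
\begin{equation}\label{eq:euler}
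\begin{aligned}
\partial_t\omega+u\cdot\nabla\omega&=0,\qquad u=K*\omega,\\
\omega(0,x)&=\omega_0(x),
\end{aligned}
\end{equation}
on $\TT^2=\RR^2/\ZZ^2$, where $K=\nabla^\perp G$ and $G$ is the mean-zero Green's function of $\Delta$. Let $L^1_0$ be the space of integrable functions of mean zero. A function $\omega\in C(\RR;L^1_0)$ is a \emph{Lagrangian solution} if there is a measurable family of measure-preserving maps $X_t$ such that, for every $t$ and almost every $a$,
\[
X_t(a)=a+\int_0^t u(s,X_s(a))\dd s,\qquad \omega(t,X_t(a))=\omega_0(a).
\]
Such solutions were constructed for $L^1$ data in the plane by Bohun, Bouchut and Crippa \cite{BBC}. A Lagrangian solution stays in the closed set
\[
\mathcal R(\omega_0)=\{f\in L^1_0:\ |\{f>s\}|=|\{\omega_0>s\}|\text{ for all }s\in\RR\}
\]
of rearrangements of its datum. We show that generically there is no other constraint. Write $\mathcal L_\pm(\omega_0)$ for the set of $L^1$ limit points of $\omega(t)$ as $t\to\pm\infty$.

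\begin{theorem}\label{thm:main}
There is a dense $G_\delta$ set $\mathcal G\subset L^1_0$ such that every $\omega_0\in\mathcal G$ has a unique Lagrangian solution, and
\[
\mathcal L_+(\omega_0)=\mathcal L_-(\omega_0)=\mathcal R(\omega_0).
\]
This solution is the limit in $C_{\mathrm{loc}}(\RR;L^1)$ of any sequence of smooth solutions whose data tend to $\omega_0$ in $L^1$. Moreover, every measure-preserving map of $\TT^2$ is the limit in measure of $X_{t_k}$ for some $t_k\to\infty$.
\end{theorem}

Theorem \ref{thm:main} is deduced from a statement about classical solutions.

\begin{theorem}\label{thm:two}
Let $f\in L^1_0$, $g\in\mathcal R(f)$ and $\ve>0$. There is $T_0$ such that, for every $T\ge T_0$, some smooth solution of \eqref{eq:euler} satisfies
\[
\|\omega(0)-f\|_{L^1}+\|\omega(T)-g\|_{L^1}<\ve .
\]
\end{theorem}

In particular, no non-zero steady state on $\TT^2$ is Lyapunov stable in $L^1$. Also, a continuous functional on $L^1_0$ which is conserved along smooth solutions, or merely monotone along them, depends only on the distribution of the vorticity.

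The functions $\omega_0(nx)$ belong to $\mathcal R(\omega_0)$ and tend weakly to zero. Thus Theorem \ref{thm:main} has the following consequence.

\begin{corollary}\label{cor:relax}
Let $\omega_0\in\mathcal G\setminus\{0\}$.
\begin{enumerate}
\item We have $\omega(t_k)\rightharpoonup0$ for some $t_k\to\infty$, so the forward orbit is not precompact in $L^1$.
\item We have $\omega(t_k')\to\omega_0$ in $L^1$ for some $t_k'\to\infty$, so the weak limit set contains an orbit which is not precompact.
\end{enumerate}
\end{corollary}

\subsection{Historical remarks}
Two conjectures organize the study of long-time behavior for \eqref{eq:euler}; see \cite{DE,Elgindi}. \v{S}ver\'ak \cite{Sverak} conjectured that generic vorticity orbits are not precompact. Shnirelman \cite{Shn13} conjectured that weak limit sets consist of precompact orbits. Both are usually posed for bounded vorticity, with compactness measured in $L^2$ or, equivalently for such data, in $L^1$.

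The predicted behavior has been established near certain shear flows in high regularity, beginning with Bedrossian and Masmoudi \cite{BM}. It also holds for large classes of scale-invariant solutions \cite{EMS,CFQ}. Alazard and Said \cite{AS} proved that the vorticity gradient is generically unbounded in time, which does not decide whether the orbit is compact. In strong norms there are wandering open sets on annular domains \cite{Nad,DEJ,EFN}, and the flow is not transitive \cite{Khesin}.

Our starting point is the paper of Suleiman \cite{Suleiman}. For the one-dimensional system governing scale-invariant solutions, he constructed an orbit which is dense in a class of odd, bounded profiles satisfying a sign condition. There the velocity is compressible, so each target can be stored in a tiny interval and used once. On $\TT^2$ area is conserved, and the same fluid must form every target. To our knowledge, Corollary \ref{cor:relax} is the first result on generic loss of compactness of the vorticity in an integral norm for the full equations.

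We do not settle the conjectures in $L^\infty$, or in $L^p$ with $p>1$. Our perturbations have small mass but large energy, as do those used by Dolce and Drivas \cite{DD} to exclude relaxation to shear flows, and a generic element of $L^1_0$ has infinite energy. The exponent in Theorem \ref{thm:two} cannot be raised: for $p>1$ the energy is continuous on $L^p$, and it is not constant on $\mathcal R(f)$ when $f\neq0$.

Several ingredients of the proof have precedents. Shnirelman \cite{Shn99} studied the transfer of one flow into another by a small external force, with errors measured on the velocity. Moving dipoles are used to absorb a Reynolds stress in the convex integration scheme of Bru\`e, Colombo and Kumar \cite{BCK}. Dorsz and Glass \cite{DG} control many point vortices by a single, externally steered one. The use of weak--strong stability to obtain generic well-posedness follows Galeati \cite{Galeati}.

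\subsection{Idea of the construction}
Two point vortices of circulations $\pm\Gamma$ at distance $d$ carry momentum $\Gamma d$ and travel with speed $\Gamma/(2\pi d)$. Suppose this dipole bounces between two other vortices at distance $\ell$. On average it pushes them apart with the force
\[
\frac{\Gamma^2}{2\pi\ell},
\]
which does not depend on $d$. As $d\to0$ its velocity field tends to zero in $L^1$, but this force remains. Moreover, the dipole can be deflected through any angle at each bounce. A shooting argument in one parameter therefore makes it follow a prescribed itinerary. In this way we can produce any force $-\Div R$ with $\|R\|_{L^1}\lesssim\Gamma^2$, for as long as we wish. The dipole adds only $2\Gamma$ to the $L^1$ norm of the vorticity.

It remains to connect two rearrangements by such a force, while changing the vorticity of the fluid particles only slightly in $L^1$. We first remove almost all the energy by rotating tiny thin rings of fluid, one at a time. The velocity is then small, although the vorticity is not, and it becomes cheap to cut the torus into invariant strips. The motion in one narrow strip can be stopped at a small cost in $L^1$. We slowly rearrange that strip into a steady shear flow, release it, and turn to the next. This leads to a steady state which depends only on the distribution of the vorticity. Time reversal gives the second half of the connection.

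\section{Evolution of point vortices}
We identify $\RR^2$ with $\mathbb C$, so that $x^\perp=ix$, and lift trajectories to the plane. The kernel $K$ is odd, and near the origin it differs from $K_0(x)=x^\perp/(2\pi|x|^2)$ by a smooth field. Since $K*1=0$, we may allow vorticities of non-zero mean and subtract the mean at the end. For a measure-preserving map $X$, let $X_\#g$ be the density of the push-forward of $g\dd x$. It equals $g\circ X^{-1}$ when $X$ is invertible.

Put $\mu(s)=s\log(3+1/s)$, which is concave and increasing. We use the standard estimates (see \cite{MPbook})
\begin{gather}
\|K(\cdot-y)-K(\cdot-y')\|_{L^1}\lesssim\mu(|y-y'|),\label{eq:K1}\\
\|K*g\|_{L^\infty}\lesssim\|g\|_{L^1}^{1/2}\|g\|_{L^\infty}^{1/2},\label{eq:K2}\\
\|K*(X_\#g-X'_\#g)\|_{L^q}\lesssim\|g\|_{L^\infty}\,\mu\big(\|X-X'\|_{L^q(\{g\neq0\})}\big),\qquad q=1,\infty.\label{eq:K3}
\end{gather}
For $q=1$, \eqref{eq:K3} follows from \eqref{eq:K1} and Jensen's inequality. For $q=\infty$, one treats separately the labels $a$ with $|x-X(a)|\le2\sup|X-X'|$. We also use Osgood's lemma: if $e(t)\le\ve+C\int_0^t\mu(e)$ on $[0,T]$ and $\ve$ is small, then $e\le\ve^{c}$ with $c=c(C,T)>0$.

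\begin{lemma}\label{lem:stab}
Let $f$ be smooth and let $\Phi$ be the flow of a smooth divergence-free field $U$. Let $X$ be a measure-preserving flow of an integrable field $u$. Set
\[
e(t)=\|X_t-\Phi_t\|_{L^1},\qquad D(t)=\|(u-K*X_{t\#}f)-(U-K*\Phi_{t\#}f)\|_{L^1}.
\]
Then on $[0,T]$, with $C=C(f,U,T)$,
\[
e(t)\le\int_0^t\big(C\mu(e)+D\big)\dd s,\qquad \|f-(\Phi_{t\#}f)\circ X_t\|_{L^1}\le Ce(t).
\]
\end{lemma}
\begin{proof}
Since $X$ preserves measure, $e(t)\le\int_0^t(\|\nabla U\|_{L^\infty}e+\|u-U\|_{L^1})\dd s$. Now apply \eqref{eq:K3}. The second bound holds because $\Phi_{t\#}f$ is Lipschitz.
\end{proof}

\subsection{Vortices in a smooth background}
Consider a background vorticity $\theta$ and finitely many vortices $z_j$ of circulations $\kappa_j\ne0$:
\begin{equation}\label{eq:vw}
\begin{gathered}
\partial_t\theta+\Big(K*\theta+\sum_j\kappa_jK(\cdot-z_j)\Big)\cdot\nabla\theta=0,\\
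\dot z_j=v_j+w_j,\qquad v_j=K*\theta(z_j)+\sum_{l\ne j}\kappa_lK(z_j-z_l).
\end{gathered}
\end{equation}
We call $F_j=-\kappa_jw_j^\perp$ the \emph{force} on $z_j$, and we call the solution \emph{free} if all $w_j$ vanish. The free system is the vortex-wave system of \cite{MP91}; see also \cite{LM}.

We only consider solutions for which $\theta$ is smooth, the vortices are distinct, and
\[
\varrho(t):=\min_j\dist(z_j(t),\supp\theta(t))>0.
\]
For these, the kernels involving the vortices can be replaced by smooth ones. The classical theory of smooth 2D Euler flows \cite{MPbook} then gives existence for as long as these distances stay positive. Free solutions conserve
\[
\mathcal H(\theta,z)=-\frac12\int\theta\,G*\theta-\sum_j\kappa_j\,G*\theta(z_j)-\sum_{j<l}\kappa_j\kappa_lG(z_j-z_l).
\]
The next lemma says that a vortex keeps the background away even when it is forced.

\begin{lemma}\label{lem:hole}
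Suppose that on a bounded interval $[0,T)$ the vortices are uniformly separated, $|w_j|\le C$ and $|\dot w_j|\le C/\varrho$. Then $\inf\varrho>0$, and no fluid particle reaches a vortex.
\end{lemma}
\begin{proof}
Near $z_j$, the relative position $y$ of a particle satisfies $\dot y=\kappa_jK_0(y)-w_j+O(\mu(|y|))$. Let
\[
\lambda=|y|\exp(2\pi\,w_j^\perp\cdot y/\kappa_j)\simeq|y|.
\]
Then $\frac{\kappa_j}{2\pi}\nabla_y^\perp\log\lambda=\kappa_jK_0-w_j$. Hence, along the particle,
\[
|\dot\lambda|\lesssim\mu(\lambda)+\lambda|y|/\varrho .
\]
Let $\lambda_*$ be the minimum of $\lambda$ over $j$ and over the nearby particles of $\supp\theta$. At a minimizer $|y|\simeq\varrho$, so $\dot\lambda_*\gtrsim-\mu(\lambda_*)$ almost everywhere while $\lambda_*$ is small. Thus $\inf\varrho>0$. It follows that $|\dot\lambda|\lesssim\mu(\lambda)$ for every nearby particle, which gives the last claim.
\end{proof}

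We will compare solutions as follows. Let $X$ be the particle flow of a solution of \eqref{eq:vw} on $[0,T]$. Consider a second configuration $(X'_\#\theta(0),z')$ and a set $\mathcal B$ of exceptional labels, and put
\begin{equation}\label{eq:e}
e=\max_j|z_j-z_j'|+\sup_{\supp\theta(0)\setminus\mathcal B}|X-X'|.
\end{equation}
Suppose $e$ is small. By \eqref{eq:K1}--\eqref{eq:K3}, the two values of $v_j$, of $\mathcal H$, and of the velocity of any particle with label in $\supp\theta(0)\setminus\mathcal B$ differ by at most
\begin{equation}\label{eq:compare}
C\big(\mu(e)+|\mathcal B|^{1/2}\big).
\end{equation}
In particular, free solutions are unique and depend continuously on the initial positions of the vortices. By Lemma \ref{lem:hole}, they exist as long as the vortices remain separated.

Free solutions are limits of smooth solutions. This is a variant of the localization theorem of Marchioro and Pulvirenti \cite{MP93}. We include a proof based on high moments, in the spirit of \cite{ISG}.

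\begin{lemma}\label{lem:desing}
Let $(\theta,z)$ be a free solution on $[0,T]$, and let $\rho_0\in C_c^\infty(\RR^2)$ be a probability density. Solve \eqref{eq:euler} with the datum
\[
\theta(0)+\sum_j\kappa_jr^{-2}\rho_0\big((\cdot-z_j(0))/r\big).
\]
As $r\to0$, the support of the $j$th transported bump converges to $z_j(t)$, uniformly on $[0,T]$.
\end{lemma}
\begin{proof}
We work on the maximal interval on which each bump lies in a small fixed disc about $z_j(t)$. Let $\kappa_j\rho$ be one bump, let $y$ be the position relative to its center of mass, and put $R_n=\|y\|_{L^n(\rho)}$. On this bump the velocity is $\kappa_jK_0*\rho+b$, where $b$ has modulus of continuity $C\mu$ uniformly in $r$. Since $\mu(s)\le\mu(R)(1+s/R)$, the contribution of $b$ to $\dot R_n$ is at most $C\mu(R_n)$, with $C$ independent of $n\le\infty$.

For even $n$, the self-induced part of $\frac{\mathrm d}{\mathrm dt}R_n^n$ is
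\[
\frac{n\kappa_j}2\iint\big(|y|^{n-2}-|y'|^{n-2}\big)\,y\cdot K_0(y-y')\,\rho\rho' ,
\]
and $|y\cdot K_0(y-y')|\le\min(|y|,|y'|)/|y-y'|$. Therefore
\[
\dot R_2\le C\mu(R_2),\qquad \dot R_n\le C\mu(R_n)+C_nR_2/R_n^2\quad(n\ge4).
\]
The first inequality gives $R_2\le r^a$ for some $a>0$. If $R_n\ge r^{a/4}$ and $r\le r_0(n)$, the last term is at most $R_n$. Hence $R_n\le r^{a'}$, with $a'\in(0,a/4]$ independent of $n$.

For an outermost particle, split the bump at $|y'|=R_\infty/2$ and use \eqref{eq:K2} on the outer part. This gives
\[
\dot R_\infty\lesssim\mu(R_\infty)+R_2/R_\infty^2+r^{-1}(2R_n/R_\infty)^{n/2}.
\]
Fix $n$ large. For small $r$, the last two terms are at most $R_\infty$ whenever $R_\infty\ge r^{a'/2}$. So $R_\infty\to0$ uniformly.

The centers of mass and the background particles therefore obey the free system up to velocity errors $o(1)$. By \eqref{eq:compare} and Osgood's lemma they converge to the given solution. In particular, the maximal interval is $[0,T]$ for small $r$.
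\end{proof}

\subsection{Evolution of a single dipole}
Consider vortices $z_\pm$ of circulations $\pm\Gamma$, with $\Gamma>0$, and a third vortex $x$ of circulation $\kappa$. Put
\[
p=z_+-z_-,\qquad q=\frac{z_++z_-}2,\qquad \nu=-\frac{ip}{|p|},\qquad \zeta=\zeta_1+i\zeta_2=\frac{x-q}{p}.
\]
An isolated dipole has velocity $\Gamma\nu/(2\pi|p|)$. Thus $\zeta_1$ is the impact parameter in units of $|p|$, and $\zeta_2<0$ means that $x$ lies ahead. The three-vortex problem is integrable; see \cite{Aref}. We need the following consequence.

\begin{lemma}\label{lem:scatter}
Let $0<|\kappa|\le\Gamma/10$. There are a compact interval $J\subset(0,\frac14]$ and a continuous function $\Theta:J\to\RR$ of oscillation at least $6\pi$ with the following property.

Let the three vortices interact through $K_0$ and be advected in addition by a field with modulus of continuity $C\mu$. Suppose that initially
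\begin{equation}\label{eq:entry}
|p|\simeq d,\qquad |x-q|=d^{1/4},\qquad \zeta_2<0,\qquad \zeta_1=\beta\in J.
\end{equation}
For small $d$, the distance $|x-q|$ returns to $d^{1/4}$ after a time $O(d^{5/4})$, transversally and with $\zeta_2>0$. During this \emph{encounter} the vortices remain distinct, $|p|\simeq d$ and $\zeta_1=O(1)$. The increment of $\log p$ is $i\Theta(\beta)+o(1)$, uniformly as $d\to0$.
\end{lemma}
\begin{proof}
\begin{enumerate}
\item First omit the additional field. Put $m=\kappa/\Gamma$ and $g=(\bar\zeta^2-\frac14)^{-1}$, and use the time $\mathrm d\tau=\Gamma\,\mathrm dt/(2\pi|p|^2)$. Since $K_0(z)=i/(2\pi\bar z)$, the equations become
\begin{equation}\label{eq:shape}
\zeta'=i\big(1+(1+2m\zeta_1)g\big),\qquad(\log p)'=-img.
\end{equation}
They conserve $|p|^2(1+2m\zeta_1)$. Moreover, $\zeta'=(1+2m\zeta_1)\nabla^\perp B$, where
\[
B=\phi(\zeta_1)-\log\frac{|\zeta+\frac12|}{|\zeta-\frac12|},\qquad\phi(s)=\frac{\log(1+2ms)}{2m}.
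\]
At an equilibrium $\zeta^2$ is real. It follows that the only equilibria are $\pm i\sqrt3/2$, and there $g=-1$.

For $0<\beta\le\frac14$, the part of the level set $B=\phi(\beta)$ with $\beta<\zeta_1\le2$ is given by
\[
\zeta_2^2=\zeta_1\coth\big(\phi(\zeta_1)-\phi(\beta)\big)-\zeta_1^2-\tfrac14 .
\]
The right side tends to $+\infty$ as $\zeta_1\downarrow\beta$ and is negative at $\zeta_1=2$. Up to its first zero, this equation defines a regular curve. That curve is a single orbit, running from $\beta-i\infty$ to $\beta+i\infty$.

Where $|\zeta_2|\ge10$, we have $\zeta_2'\ge\frac12$ and $g=O(\zeta_2^{-2})$. Hence the total increment of $\log p$ is $i\Theta(\beta)$, where
\[
\Theta(\beta)=-m\int\operatorname{Re}g\dd\tau
\]
is continuous in $\beta$.

\item We claim that $|\Theta(\beta)|\to\infty$ as $\beta\to0$. Let $\mathcal N$ be a neighborhood of the equilibria on which $\operatorname{Re}g\le-\frac12$. The compact set $\{0\le\zeta_1\le2,\ |\zeta_2|\le10,\ B\ge0\}\setminus\mathcal N$ is covered by finitely many flow boxes, each of which meets a level set of $B$ in at most one arc. So the part of the integral outside $\mathcal N$ is bounded uniformly in $\beta$.

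As $\beta\to0$, the orbit crosses the line $\zeta_2=-10$ at a point tending to $-10i$. The forward orbit of $-10i$ converges to $-i\sqrt3/2$. Hence the time spent in $\mathcal N$ tends to infinity. This proves the claim, and we choose $J$ accordingly.

\item The additional field adds $O(d^2|\log d|(1+|\zeta|))$ to the first equation in \eqref{eq:shape} and $O(d^2|\log d|)$ to the second. Near the orbits above, $\nabla B$ is bounded. As long as $\zeta$ stays near them and $|\zeta|,\tau\lesssim d^{-3/4}$, the change in $B$ is therefore $O(d^{1/2}|\log d|)$.

Fix $M$ large. In the region $|\zeta_2|\ge M$, this bound keeps $\zeta_1$ close to $\beta$ and gives $\zeta_2'\ge\frac12$. There $\log p$ changes by $O(1/M)+o(1)$, and $|x-q|=|p||\zeta|$ has non-zero derivative, with the sign of $\zeta_2$. In the region $|\zeta_2|\le M$, the solution converges to the unperturbed orbit by continuous dependence. Letting $d\to0$ and then $M\to\infty$ proves the lemma.\qedhere
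\end{enumerate}
\end{proof}

\section{An auxiliary construction}
Let $U$ be a smooth, divergence-free, mean-zero field on $\RR\times\TT^2$, with flow $\Phi$ and vorticity $\Omega$. We call $U$ a \emph{$\delta$-solution} if, for some smooth pressure $P$ and some smooth symmetric tensor $R$,
\begin{equation}\label{eq:pseudo}
\begin{gathered}
\partial_tU+\Div(U\otimes U+R)+\nabla P=0,\qquad\sup_t\|R(t)\|_{L^1}\le\delta,\\
\sup_{s,t}\|\Omega(t)\circ\Phi_t-\Omega(s)\circ\Phi_s\|_{L^1}\le\delta.
\end{gathered}
\end{equation}

\begin{question}
Does a $\delta$-solution stay close to a true solution on arbitrarily long time intervals?
\end{question}

This section gives a positive answer, with a constant that depends neither on the interval nor on $U$.

\begin{proposition}[Shadowing Lemma]\label{prop:shadow}
There is an absolute constant $C$ with the following property. If $U$ is a $\delta$-solution with $0<\delta\le1$ and $T>0$, then some smooth mean-zero solution of \eqref{eq:euler} satisfies
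\[
\sup_{0\le t\le T}\|\omega(t)-\Omega(t)\|_{L^1}\le C\sqrt\delta .
\]
\end{proposition}

Throughout the proof we fix $U$, $\delta$ and $T$, on which the other constants may depend, and we work on $[0,T+1]$.

\subsection{A forced system of vortices}
Add $(|R|^2+\delta^2)^{1/2}\,\mathrm{Id}$ to $R$. This only changes the pressure, and it gives
\begin{equation}\label{eq:Rpos}
R\ge0,\qquad\int\tr R\le6\delta.
\end{equation}
Put
\[
\mathcal F=-\Div R,\qquad f=\Omega(0),\qquad\bar\theta=\Phi_\#f,\qquad h=\Omega-\bar\theta .
\]
Then $\int h=0$, $\|h\|_{L^1}\le\delta$, and $\partial_th+\Div(hU+\mathcal F^\perp)=0$.

We represent $h+\delta$ as a difference of two positive densities. Let $\rho^-$ be $(h^2+\delta^2)^{1/2}$ plus the positive function of time which makes $\int\rho^-=3\delta$. Let $\rho^+=\rho^-+h+\delta>0$. Define
\[
Q^-=-\nabla\Delta^{-1}(\partial_t\rho^-+U\cdot\nabla\rho^-),\qquad Q^+=Q^-+\mathcal F^\perp,\qquad V^\pm=U+Q^\pm/\rho^\pm .
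\]
These fields are smooth, and $\partial_t\rho^\pm+\Div(\rho^\pm V^\pm)=0$.

Take a square grid of $N$ points in $\TT^2$. For each grid point $a$ and each sign, introduce a vortex of circulation $\kappa_j=\pm\rho^\pm(0,a)/N$, and let $Y_j^0(t)$ be the trajectory of $V^\pm$ starting at $a$. Paths of the same sign stay at distance $\gtrsim N^{-1/2}$ from each other. We translate all the negative paths by a common vector of length at most $1/N$, so that no two paths collide. Almost every vector will do, because the bad ones form finitely many smooth curves. As $N\to\infty$,
\[
\sum_j|\kappa_j|\to7\delta,\qquad\bar\kappa:=\sum_j\kappa_j\to\delta .
\]

Cut off $f$ near the points $Y_j^0(0)$ to obtain a smooth $\theta_0$ with $|\theta_0|\le|f|$ and $\|\theta_0-f\|_{L^1}\le1/N$. Let $\theta$ solve the first equation of \eqref{eq:vw} with datum $\theta_0$ and with vortices at
\begin{equation}\label{eq:c}
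Y_j=Y_j^0+c(t),\qquad\bar\kappa\,\dot c=\sum_j\kappa_j\big(K*\theta(Y_j)-\dot Y_j^0\big),\qquad c(0)=0.
\end{equation}
Define $w_j=\dot Y_j-v_j$ and $F_j=-\kappa_jw_j^\perp$. The common translation $c$ creates no collisions, and it is chosen so that
\begin{equation}\label{eq:balance}
\sum_jF_j=0 .
\end{equation}

For fixed $N$, the $w_j$ are bounded. If $u$ is the fluid velocity in \eqref{eq:vw}, then
\[
\Big|\frac{\mathrm d}{\mathrm dt}K*\theta(Y_j)\Big|=\Big|\int\nabla K(Y_j-x)\big(\dot Y_j-u(x)\big)\theta(x)\dd x\Big|\le\frac{C_N}\varrho .
\]
Hence $|\dot w_j|\le C_N/\varrho$. By Lemma \ref{lem:hole}, the solution exists on $[0,T+1]$, and $F=(F_j)$ is Lipschitz in time.

\begin{lemma}\label{lem:meanfield}
As $N\to\infty$, uniformly in time, we have $c\to0$, $\dot c\to0$, $K*\theta\to K*\bar\theta$ in $L^\infty$, and
\begin{equation}\label{eq:field}
\sum_j\kappa_jK(\cdot-Y_j)\to K*h\quad\text{in }L^1.
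\end{equation}
\end{lemma}
\begin{proof}
Let $X$ be the particle flow and put $e=\|X-\Phi\|_{L^1}$. The integrals of $U$, $\mathcal F$ and $\Omega U$ vanish. Convergence of Riemann sums therefore gives
\begin{equation}\label{eq:mom}
\sum_j\kappa_j\dot Y_j^0\to\int\big((h+\delta)U+\mathcal F^\perp\big)=-\int\bar\theta\,U=-\frac{\mathrm d}{\mathrm dt}\int(\Phi_t-\mathrm{id})f .
\end{equation}
Since $K$ is odd, we also have $\sum_j\kappa_jK*\theta(Y_j)=-\frac{\mathrm d}{\mathrm dt}\int(X_t-\mathrm{id})\theta_0$. Integrating \eqref{eq:c}, we obtain $|c|\le Ce+o(1)$.

By \eqref{eq:K1}, the two sides of \eqref{eq:field} differ in $L^1$ by at most $C\mu(|c|)+o(1)$. Thus $D\le C\mu(e)+o(1)$ in Lemma \ref{lem:stab}, and Osgood's lemma gives $e\to0$. This proves that $c\to0$, that \eqref{eq:field} holds, and that $\theta\to\bar\theta$ in $L^1$. The convergence of $K*\theta$ follows from \eqref{eq:K2}. Finally, by \eqref{eq:c} and \eqref{eq:mom},
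\[
\bar\kappa\,\dot c\to\int h\,K*\bar\theta+\int\bar\theta\,K*h=0.\qedhere
\]
\end{proof}

\subsection{Estimate of the forces}
Lift a configuration $x=(x_j)$ of vortices periodically to the plane. An \emph{edge} $\gamma$ is a segment from a point $y=x_l$ to a different point $y'=x_j+n$, where $n\in\ZZ^2$. We label it by $(l,j,n)$ and allow $l=j$. Let $\ell_\gamma(x)$ be its length. Let $\Pi_\gamma(x)$ be the system of forces which applies
\[
\frac{y'-y}{|y'-y|^2}\ \text{ to the vortex }j,\qquad-\frac{y'-y}{|y'-y|^2}\ \text{ to the vortex }l.
\]
Reversing an edge does not change $\Pi_\gamma$.

Let $\mathcal C(x)$ be the convex hull of all the $\Pi_\gamma(x)$, regarded as a subset of the space \eqref{eq:balance}. Its support function at $\xi=(\xi_j)$ is
\[
\mathfrak m(\xi)=\sup_\gamma\frac{(\xi_j-\xi_l)\cdot(y'-y)}{|y'-y|^2}.
\]
For any pair $l,j$, we can choose $n$ so that $y'-y$ is within distance $1$ of the vector of length $10$ in the direction of $\xi_j-\xi_l$. Hence
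\begin{equation}\label{eq:osc}
\max_{j,l}|\xi_j-\xi_l|\le14\,\mathfrak m(\xi).
\end{equation}
In particular, $0$ is an interior point of $\mathcal C(x)$. From now on, we define $\sigma$ and $\Gamma>0$ by
\[
\sigma=\frac{\Gamma^2}{2\pi}=8\delta .
\]

\begin{lemma}\label{lem:hull}
If $N$ is large, then $F(t)$ lies in the interior of $\sigma\mathcal C(Y(t))$ for all $t\in[0,T+1]$.
\end{lemma}
\begin{proof}
It suffices to show that $\sum_jF_j\cdot\xi_j\le7\delta\,\mathfrak m(\xi)$ for all $\xi$. Suppose this fails along a sequence $N\to\infty$, at times converging to some $t$. By \eqref{eq:balance} and \eqref{eq:osc}, we may assume that $\mathfrak m(\xi^N)=1$ and that the $\xi_j^N$ are uniformly bounded.
\begin{enumerate}
\item Pass to a Hausdorff limit of the sets $\{(Y_j,\xi_j^N)\}\subset\TT^2\times\RR^2$. The limit is the graph of a bounded, periodic, possibly multi-valued field $\xi$, defined everywhere, which satisfies
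\[
(\xi(y')-\xi(y))\cdot(y'-y)\le|y'-y|^2,\qquad y,y'\in\RR^2.
\]
On each line parallel to a coordinate axis, the corresponding component of $y-\xi(y)$ is monotone. So $\xi$ is single-valued at almost every $y$. At such a point, $\xi_j^N\to\xi(y)$ whenever $Y_j\to y$.

The symmetric gradient of any mollification of $\xi$ is at most $\mathrm{Id}$. Integrating by parts and using \eqref{eq:Rpos}, we get
\begin{equation}\label{eq:work}
\int\mathcal F\cdot\xi\le\int\tr R\le6\delta.
\end{equation}

\item Fix a small $\eta>0$ and a smooth radial cutoff $0\le\chi\le1$, supported in $|x|\le\eta$ and equal to $1$ near $0$. In the interaction between vortices, split $K=\chi K_0+(K-\chi K_0)$. The contribution of $\chi K_0$ to $\sum_jF_j\cdot\xi_j^N$ is
\[
-\frac1{4\pi}\sum_{j\ne l}\kappa_j\kappa_l\,\chi(Y_j-Y_l)\frac{(\xi^N_j-\xi^N_l)\cdot(Y_j-Y_l)}{|Y_j-Y_l|^2},
\]
where nearest lifts are used. For pairs of opposite signs, the quotient is at most $1$ and has a non-negative coefficient. These pairs contribute at most $C\eta^2+o(1)$. Vortices of the same sign are separated by $cN^{-1/2}$, and the quotient is $O(|Y_j-Y_l|^{-1})$. These pairs contribute $O(\eta)$.

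By Lemma \ref{lem:meanfield}, the remaining part of $w_j$ equals $(Q^\pm/\rho^\pm)(Y_j)+O(\eta)+o(1)$. Dominated convergence now gives
\[
\limsup\sum_jF_j\cdot\xi_j^N\le-\int(Q^+-Q^-)^\perp\cdot\xi+C\eta=\int\mathcal F\cdot\xi+C\eta .
\]
By \eqref{eq:work}, this is less than $7\delta$ for small $\eta$, a contradiction.\qedhere
\end{enumerate}
\end{proof}

\subsection{Producing the forces with a dipole}
Fix $N$ so large that Lemma \ref{lem:hull} holds and $|\kappa_j|\le\Gamma/10$. In this subsection constants may depend on $N$, and $o(1)$ refers to the limit $d\to0$.

\begin{lemma}\label{lem:dipole}
For small $d$, there is a free solution on $[0,T]$ with initial background $\theta_0$, vortices $x_j$ of circulations $\kappa_j$, and two further vortices $z_\pm$ of circulations $\pm\Gamma$, such that
\[
\sup_{[0,T]}\Big(\max_j|x_j-Y_j|+|z_+-z_-|\Big)=o(1).
\]
\end{lemma}
\begin{proof}
\begin{enumerate}
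\item \emph{Weights.} Call an edge \emph{clear} if it contains no lifted vortex other than its ends. Any edge $\gamma$ is divided by the vortices on it into clear edges $\gamma'$, and
\[
\Pi_\gamma=\sum_{\gamma'}\frac{\ell_{\gamma'}}{\ell_\gamma}\,\Pi_{\gamma'}.
\]
So the clear edges generate $\mathcal C$, and they connect all the vortices.

By Lemma \ref{lem:hull}, at each time $F/\sigma$ is a strictly positive convex combination of finitely many $\Pi_\gamma$, belonging to clear edges, which affinely span the space \eqref{eq:balance}. This persists at nearby times, with Lipschitz weights. A partition of unity in time gives a finite family of edges and Lipschitz weights $\lambda_\gamma\ge0$ with
\[
\sum_\gamma\lambda_\gamma(t)=1,\qquad F(t)=\sigma\sum_\gamma\lambda_\gamma(t)\,\Pi_\gamma(Y(t)).
\]

Call an edge \emph{available at $t$} if, at all times within $\eta_0$ of $t$, it has distance at least $\eta_0$ from the lifted points of $Y$ other than its ends. By compactness, we can enlarge the finite family and choose $\eta_0>0$ so that two properties hold. An edge is available at $t$ whenever $\lambda_\gamma(t)>0$. At each $t$, the available edges of the family connect all the vortices.

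\item \emph{The itinerary.} The dipole will pay for the changes in the energy of the forced solution. We therefore expect its size to be $d\Lambda(t)$, where
\[
\sigma\log\Lambda(t)=\mathcal H(\theta_0,Y(0))-\mathcal H(\theta(t),Y(t)).
\]
The function $\Lambda$ is positive and Lipschitz. To a walk $\gamma_0,\gamma_1,\dots$ starting at the first vortex, assign the nominal times
\[
s_0=0,\qquad s_{k+1}=s_k+\frac{2\pi d}\Gamma\Lambda(s_k)\,\ell_{\gamma_k}(Y(s_k)).
\]

We build the walk in blocks. In a block starting at nominal time $s$, take in turn each edge $\gamma$ with $\lambda_\gamma(s)>0$. Reach it by a bounded number of edges available at $s$. Then go back and forth along it for a nominal time $\lambda_\gamma(s)\sqrt d+O(d)$. Each block lasts $\sqrt d+O(d)$. Consequently, as long as $s_k\le T+\frac34$,
\begin{equation}\label{eq:nominal}
\sigma\sum_{l<k}(s_{l+1}-s_l)\,\Pi_{\gamma_l}(Y(s_l))=\int_0^{s_k}F\dd s+O(\sqrt d).
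\end{equation}

\item \emph{The induction.} Let $J_j$ be the interval given by Lemma \ref{lem:scatter} for $\kappa_j$. Start with $x_j(0)=Y_j(0)$, and place the dipole in the position \eqref{eq:entry} relative to $x_1$, with $p=d$. For small $d$ it lies outside $\supp\theta_0$. The shooting parameter is $\beta\in I_0:=J_1$.

We construct compact intervals $I_0\supset I_1\supset\cdots$ and times $0=t_0<t_1<\cdots$, with $t_k$ continuous on $I_k$. For $\beta\in I_k$ we require the following.
\begin{enumerate}
\item For $l<k$, the interval $[t_l,t_{l+1}]$ consists of an encounter with the first vertex of $\gamma_l$, followed by a flight along $\gamma_l$ as in step 4.
\item At time $t_k$, \eqref{eq:entry} holds relative to the first vertex $x_j$ of $\gamma_k$. Moreover, $\zeta_1(t_k)$ maps $I_k$ onto $J_j$.
\item For $l\le k$, we have $|t_l-s_l|+|x(t_l)-Y(t_l)|\le\eta_1$.
\end{enumerate}
Here $\eta_1$ is a small constant depending on $\eta_0$ and $Y$.

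Let $\theta^d$ be the background of the free solution. At time $t_k$ the dipole is at distance $\gtrsim d^{1/4}$ from the other vortices, so its interaction energy with the rest of the system is $O(d^{3/4})$. Conservation of energy gives
\begin{equation}\label{eq:size}
\sigma\log\frac{|p(t_k)|}d=\mathcal H(\theta_0,Y(0))-\mathcal H(\theta^d(t_k),x(t_k))+o(1).
\end{equation}
Thus (c) implies that $|p(t_k)|\simeq d$, with constants independent of $k$ and $\beta$. The error terms below are uniform in the same sense.

\item \emph{Shooting.} Assume (a)--(c) for $k$, with $s_k\le T+\frac12$. The background, the other vortices and the smooth part of $K$ produce a field with modulus of continuity $C\mu$. So Lemma \ref{lem:scatter} applies, and the encounter ends at a time depending continuously on $\beta\in I_k$.

At that time, let $\alpha(\beta)$ be a continuous determination of the angle between $\nu$ and the direction from $q$ to the last vertex of $\gamma_k$. By (a) and (c), this direction and $\nu(t_k)$ both stay in small arcs as $\beta$ varies. By (b), the oscillation of $\alpha$ is at least $3\pi$. Hence some compact subinterval of $I_k$ is mapped by $\alpha$ onto $[-d^{1/3},d^{1/3}]$, modulo $2\pi$. We restrict $\beta$ to it.

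The ray from $q$ in the direction $\nu$ now leads away from the first vertex of $\gamma_k$ and passes within $O(d^{1/3})$ of the last. In between, it stays at distance at least $\eta_0/2$ from the other lifted vortices. As long as the dipole is at distance $\gtrsim d^{1/4}$ from all the vortices,
\begin{equation}\label{eq:flight}
\dot p=O(d^{1/2}),\qquad\dot x_j=v_j+O(d^{1/2}),\qquad\dot q=\frac{\Gamma\nu}{2\pi|p|}+O(d^{-1/4}).
\end{equation}
Here and below, $v_j$ is computed from $(\theta^d,x)$ without the dipole. Over a time $O(d)$, the vector $p$ changes by $O(d^{3/2})$, and $q$ stays within $O(d^{1/2})$ of the ray.

It follows that $q$ enters the circle of radius $d^{1/4}$ about the last vertex, transversally, at a time $t_{k+1}$ which is continuous in $\beta$. It satisfies
\begin{equation}\label{eq:duration}
t_{k+1}-t_k=(1+o(1))\frac{2\pi}\Gamma|p(t_k)|\,\ell_{\gamma_k}(x(t_k)).
\end{equation}
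For $\alpha=\pm d^{1/3}$, the new impact parameters $\zeta_1(t_{k+1})$ have opposite signs and size $\simeq d^{-2/3}$. We can therefore choose $I_{k+1}$ so that (a) and (b) hold for $k+1$.

\item \emph{The forces.} It remains to recover (c). Fix $\beta\in I_{k+1}$. During an encounter with $x_j$, the singular interactions cancel in the derivative of $\kappa_jx_j+\Gamma p$. Thus
\[
\frac{\mathrm d}{\mathrm dt}(\kappa_jx_j+\Gamma p)=\kappa_jv_j+O(\mu(d)),\qquad\dot x_l=v_l+O(d)\quad(l\ne j).
\]
Combine this with \eqref{eq:flight}. Apart from the integral of $\kappa_jv_j$ and an error $o(d)$, each flight adds $\Gamma p$ to $\kappa_jx_j$ at its last vertex and subtracts it at its first vertex. We have $\Gamma p=\Gamma|p|\nu^\perp$, where $\nu$ is within $o(1)$ of the direction of the edge. There are $O(1/d)$ flights. By \eqref{eq:duration}, for $n\le k$ and $t\in[t_n,t_{n+1}]$,
\begin{equation}\label{eq:impulse}
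\kappa_j(x_j(t)-x_j(0))=\int_0^t\kappa_jv_j\dd s+\sigma\sum_{l<n}(t_{l+1}-t_l)\,\Pi_{\gamma_l}(x(t_l))_j^\perp+o(1).
\end{equation}

\item \emph{Closing the estimate.} By \eqref{eq:K1}, the velocity induced by the dipole has $L^1$ norm $O(\mu(d))$. Let $\mathcal B$ be the set of labels for which the integral of its modulus along the particle, over $[0,t_{k+1}]$, exceeds $d^{1/2}$. Since the flow preserves measure, $|\mathcal B|=o(1)$.

Let $e(t)$ be the distance \eqref{eq:e} between $(\theta^d,x)$ and $(\theta,Y)$, and set
\[
E(t)=\sup_{s\le t}e(s)+\max_{t_l\le t}|t_l-s_l|.
\]
While $E$ is small, \eqref{eq:compare}, \eqref{eq:size} and \eqref{eq:duration} give
\[
|(t_{l+1}-t_l)-(s_{l+1}-s_l)|\le Cd\big(\mu(E(t_l))+o(1)\big).
\]
Since $t_{l+1}-t_l\simeq d$, we obtain $|t_n-s_n|\le o(1)+C\int_0^{t_n}\mu(E)$. By \eqref{eq:nominal}, the sum in \eqref{eq:impulse}, with its factor $\sigma$, then differs from $\int_0^tF_j^\perp$ by at most $o(1)+C\int_0^t\mu(E)$.

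The forced solution satisfies $\kappa_j\dot Y_j=\kappa_jv_j+F_j^\perp$, with $v_j$ computed from $(\theta,Y)$. Subtract this from \eqref{eq:impulse}, and apply \eqref{eq:compare} to the vortices and to the background particles outside $\mathcal B$. The result is
\[
E(t)\le o(1)+C\int_0^t\mu(E(s))\dd s .
\]
The jumps of $E$ are $O(d)$. Osgood's lemma and a continuity argument give $E(t_{k+1})=o(1)$, uniformly in $k$ and $\beta$. This proves (c) for small $d$.

After finitely many steps, $s_k>T+\frac12$ and hence $t_k>T$. Any $\beta\in I_k$ gives the required solution.\qedhere
\end{enumerate}
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:shadow}]
Apply Lemma \ref{lem:desing} to the free solution of Lemma \ref{lem:dipole}. We obtain a smooth solution $\omega$, with flow $X$, and for large $N$,
\[
\|\omega(0)-f\|_{L^1}\le\frac1N+\sum_j|\kappa_j|+2\Gamma\le8\delta+8\sqrt{\pi\delta}.
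\]
Let $r\to0$, then $d\to0$, and then $N\to\infty$. By \eqref{eq:K1} and \eqref{eq:field}, the field $K*X_\#(\omega(0)-f)$ tends to $K*h$ in $L^1$, uniformly on $[0,T]$. Thus $D\to0$ in Lemma \ref{lem:stab}, and we can choose the parameters so that $\|X_\#f-\bar\theta\|_{L^1}\le\delta$. Since
\[
\omega-\Omega=X_\#(\omega(0)-f)+(X_\#f-\bar\theta)-h,
\]
we get $\|\omega-\Omega\|_{L^1}\le10\delta+8\sqrt{\pi\delta}$. Subtracting the mean of $\omega$ at most doubles this bound.
\end{proof}

\section{Construction of $\omega_0$}
For smooth $f,g\in L^1_0$, write $f\leadsto_\delta g$ if there are $T\ge0$ and a $\delta$-solution with $\Omega(0)=f$ and $\Omega(T)=g$ which solves the Euler equations for $t\le0$ and for $t\ge T$. Two such fields can be concatenated smoothly. The sum of their stresses is a stress for the result, because $\Div R$ is a gradient wherever the Euler equations hold. Together with time reversal, this gives
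\begin{equation}\label{eq:rules}
f\leadsto_\delta g\leadsto_{\delta'}g'\ \Longrightarrow\ f\leadsto_{\delta+\delta'}g',\qquad\qquad f\leadsto_\delta g\ \Longrightarrow\ -g\leadsto_\delta-f .
\end{equation}

To verify the second line of \eqref{eq:pseudo}, it suffices to find a scalar $\theta$, transported by $U$, with $\|\Omega-\theta\|_{L^1}\le\delta/2$. We write $\Div^{-1}$ for the operator which sends a mean-zero field $a$ to the symmetric tensor $\nabla b+\nabla b^\top-(\Div b)\mathrm{Id}$, where $b=\Delta^{-1}a$. It is a right inverse of $\Div$ and is bounded on $L^1$.

In the transport equations below, the velocity is divergence-free and is the sum of a given smooth field and a classical operator of order $-1$ applied to $\theta$. They have global smooth solutions, by the same proof as for \eqref{eq:euler}.

\subsection{Removing the energy}
Write $\mathcal E(\theta)=-\frac12\int\theta\,G*\theta=\frac12\|K*\theta\|_{L^2}^2$.

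\begin{lemma}\label{lem:damp}Let $f\in L^1_0$ be smooth and let $\delta,\eta>0$. Then $f\leadsto_\delta f_1$ for some smooth $f_1\in\mathcal R(f)$ with $\mathcal E(f_1)\le\eta^2$.
\end{lemma}
\begin{proof}
Let $A=\|f\|_{L^\infty}$. Consider a smooth $\theta_0\in\mathcal R(f)$ with $\mathcal E(\theta_0)>\eta^2$. We describe an operation which lowers its energy by a fixed amount. It involves three small parameters $w,a,\ell$, chosen in this order and depending only on $A,\eta,\delta$.
\begin{enumerate}
\item \emph{Rotating a ring.} Fix a non-zero $\alpha_0\in C_c^\infty(0,1)$ with $|\alpha_0|\le1$ and $\int\alpha_0=0$. Put
\[
\alpha(s)=s^{-3}\alpha_0\big((s-1)/w\big),\qquad V(y)=\alpha(|y|)\,y^\perp .
\]
The time-one map of $V$ is $y\mapsto y+Z(y)$, where $Z$ is supported in the ring $1\le|y|\le1+w$. By rotational symmetry, $\int(k\cdot Z)^2\dd y\simeq w|k|^2$ for every vector $k$.

For $x_0\in\TT^2$, let $\varphi(x)=x+\ell Z((x-x_0)/\ell)$. With $\psi_0=G*\theta_0$, we have
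\[
\mathcal E(\varphi_\#\theta_0)-\mathcal E(\theta_0)=-\int(\psi_0\circ\varphi-\psi_0)\,\theta_0+\mathcal E(\varphi_\#\theta_0-\theta_0).
\]
The average over $x_0$ of the first term on the right is
\[
-\ell^2\sum_{k\ne0}\frac{|\hat\theta_0(k)|^2}{4\pi^2|k|^2}\int\big(1-\cos(2\pi\ell\,k\cdot Z(y))\big)\dd y .
\]
Since $\mathcal E(\theta_0)>\eta^2$, we have $\sum_{|k|\le A/\eta}|\hat\theta_0(k)|^2\ge\eta^2$. So for small $\ell$ the average is at most $-cw\eta^2\ell^4$, with an absolute constant $c>0$.

The function $\varphi_\#\theta_0-\theta_0$ has mean zero, is bounded by $2A$, and is supported in the rescaled ring. In its energy we may replace $G$ by $G-\frac1{2\pi}\log\ell$. As the logarithm is integrable along circles, this energy is $O(A^2w^2\ell^4)$. Fix $w$ small. Then for every small $\ell$ there is a point $x_0$ with
\begin{equation}\label{eq:drop}
\mathcal E(\varphi_\#\theta_0)\le\mathcal E(\theta_0)-\tfrac12cw\eta^2\ell^4 .
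\end{equation}

\item \emph{The cost.} Fix $\chi\in C_c^\infty(0,1)$ with $\int\chi=1$. Put $u_0=K*\theta_0(x_0)$, $\tau=\ell^2/a$, and
\[
v(t,x)=\frac a\ell\,\chi\Big(\frac t\tau\Big)V(y),\qquad y=\frac{x-x_0-tu_0}\ell .
\]
Let $\theta$ be transported from $\theta_0$ by $U=u+v$, where $u=K*\theta$. Then
\[
\|\Omega-\theta\|_{L^1}\le C_wa,\qquad\|v\|_{L^1}\le C_wa\ell,\qquad\|v\|_{L^2}^2\le C_wa^2 .
\]
Up to a gradient, $\partial_tU+\Div(U\otimes U)$ equals
\[
\frac{a^2}{\ell^3}\chi'\Big(\frac t\tau\Big)V(y)+\Div\big((u-u_0)\otimes v+v\otimes(u-u_0)+v\otimes v\big)-\Big(\theta v^\perp-\int\theta v^\perp\Big).
\]
We have $V=\Div S$, where
\[
S(y)=\frac{y\otimes y^\perp+y^\perp\otimes y}{|y|^4}\int_0^{|y|}\alpha(s)s^3\dd s .
\]
This tensor has compact support because $\int\alpha_0=0$. Use $S$ for the first term above and $\Div^{-1}$ for the last. We obtain a stress, vanishing near $t=0$ and $t=\tau$, with
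\[
\|R\|_{L^1}\le C_w(a^2+Aa\ell).
\]
Fix $a$ so small that this bound and $C_wa$ are at most $\delta/2$ for all $\ell\le1$.

\item \emph{The effect.} Constants may now depend on $A,w,a$. Let $X$ and $\tilde X$ be the flows of $u+v$ and $u_0+v$, and put $\tilde\theta=\tilde X_\#\theta_0$. Then $\tilde\theta(\tau)$ is a translate of $\varphi_\#\theta_0$.

On $[0,\tau]$ every particle moves by $O(\ell)$. So $|u-u_0|\lesssim\mu(\ell)$ within distance $O(\ell)$ of $x_0$, by \eqref{eq:K1} and \eqref{eq:K3}. Also $\int_0^\tau\|\nabla v\|_{L^\infty}\lesssim1$. Gr\"onwall's inequality gives $|X-\tilde X|\lesssim\ell^2$ for all labels, and $|X-\tilde X|\lesssim\ell^2\mu(\ell)$ for labels within $O(\ell)$ of $x_0$. Only the latter can meet the support of $v$.

Now
\[
\frac{\mathrm d}{\mathrm dt}\mathcal E(\theta)=-\int\theta_0\,\big(v\cdot\nabla G*\theta\big)\circ X,
\]
and the same formula holds with tildes. By \eqref{eq:K3}, $\|\nabla G*(\theta-\tilde\theta)\|_{L^\infty}\lesssim\mu(\ell^2)$. Hence
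\[
|\mathcal E(\theta(\tau))-\mathcal E(\tilde\theta(\tau))|\lesssim\tau\ell^2\Big(\mu(\ell)+\frac{\mu(\ell^2)}\ell\Big)=o(\ell^4),
\]
uniformly in $\theta_0$.
\end{enumerate}
Fix $\ell$ small. By \eqref{eq:drop}, each operation lowers the energy by a fixed amount, so finitely many operations bring it below $\eta^2$. The costs do not accumulate: the stresses have disjoint supports in time, and the same transported scalar $\theta$ serves throughout.
\end{proof}

\subsection{Rearranging one strip at a time}
For a rectangle or strip $S$, let $f_S^*$ be the non-increasing function on $(0,1)$ which has the distribution of $f$ under normalized measure on $S$. Write $f^*=f^*_{\TT^2}$. We use the classical fact that
\begin{equation}\label{eq:rearr}
\inf_\varphi\frac1{|S|}\int_S|\varphi_\#f-g|=\|f_S^*-g_S^*\|_{L^1(0,1)},
\end{equation}
where $\varphi$ ranges over the time-one maps of smooth stream functions compactly supported in the interior of $S$; compare \cite{BG}. Indeed, rearrangement is an $L^1$ contraction. For functions constant on the cells of a grid, the right side is attained by a permutation of the cells. An exchange of two adjacent cells is approximated by a half-turn along centrally symmetric closed curves which fill most of their union.

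Divide $\TT^2$ into $M$ equal horizontal strips $S_1,\dots,S_M$.

\begin{lemma}\label{lem:freeze}
Let $A,\delta>0$ and $M\ge A/\delta$. There is $\eta>0$ with the following property. Let $f$ and $g=g(x_2)$ be smooth functions of mean zero, bounded by $A$, with $H^{-1}$ norms at most $\eta$. Suppose that
\[
\|f^*_{S_j}-g^*_{S_j}\|_{L^1}\le5\delta\qquad\text{for every }j.
\]
Then $f\leadsto_{C\delta}g$, with an absolute constant $C$. The same holds for vertical strips and $g=g(x_1)$.
\end{lemma}
\begin{proof}
Choose cutoffs $0\le\chi_j(x_2)\le1$, supported inside $S_j$, whose sum $\chi$ equals $1$ outside a set of measure $\delta/A$. We write $C'$ for constants depending on $A$ and on these cutoffs. Define
\[
\psi_j[\theta]=\chi_j(\Delta-1)^{-1}(\chi_j\theta),\qquad\psi_g=G*g .
\]
We transport $\theta$ from $f$ by $U=\nabla^\perp\psi$, changing $\psi$ in three stages. Each switch below is a convex interpolation over one unit of time, with a fixed smooth profile which is flat at both ends.
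\begin{enumerate}
\item Switch from $G*\theta$ to $\sum_j\psi_j[\theta]$. Meanwhile,
\[
\|\partial_t\theta\|_{H^{-1}}\le A\|U\|_{L^2}\le C'\|\theta\|_{H^{-1}},
\]
so $\|\theta\|_{H^{-1}}\le C'\eta$. From then on, the strips are invariant and evolve independently. While the stream function in $S_j$ is a multiple of $\psi_j[\theta]$, we have
\[
\frac12\frac{\mathrm d}{\mathrm dt}\|\chi_j\theta\|_{H^{-1}}^2=-\int\psi_j[\theta]\,\partial_t\theta=0.
\]
Thus a strip can wait for any length of time with $\|\chi_j\theta\|_{H^{-1}}\le C'\eta$.

Let $\tilde f$ be the value of $\theta$ at the end of this stage. The mean displacement of the particles has been at most $C'\eta$. For small $\eta$, the set of particles which have changed strips is so small that $\|\tilde f^*_{S_j}-f^*_{S_j}\|_{L^1}\le\delta$ for every $j$.

\item For $j=1,\dots,M$ in turn, switch off $\psi_j[\theta]$. By \eqref{eq:rearr}, a flow supported in $S_j$ achieves
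\[
\int_{S_j}|\theta-g|\le7\delta/M .
\]
Run this flow so slowly that its stream function, and the time derivative of its stream function, have $C^2$ norms at most $\eta$. Then switch on the stream function $\chi_j\psi_g$. This is a shear flow, which preserves $g$, so the displayed inequality persists.

\item Switch on $(1-\chi)\psi_g$. Now $U=K*g$, which is a steady solution.
\end{enumerate}
Throughout, $\|U\|_{L^2}\le C'\eta$. Since $\|\partial_t\theta\|_{H^{-1}}\le A\|U\|_{L^2}$, we also have $\|\partial_tU\|_{L^2}\le C'\eta$. So for small $\eta$ the stress $R=-U\otimes U-\Div^{-1}\partial_tU$ has $L^1$ norm at most $\delta$.

Whenever they are in use, the stream functions above satisfy
\[
\Delta\psi_j[\theta]=\chi_j^2\theta+O_{L^2}(C'\eta),\qquad\Delta(\chi_j\psi_g)=\chi_jg+O_{L^2}(C'\eta).
\]
The set $\{\chi\ne1\}$ and the one strip being processed have total measure at most $2\delta/A$. Outside them, $\Omega$ equals $\theta$ in the waiting strips and $g$ in the finished strips, up to $O_{L^2}(C'\eta)$. Hence $\|\Omega-\theta\|_{L^1}\le C\delta$ at all times.
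\end{proof}

\subsection{Two targets}
\begin{proof}[Proof of Theorem \ref{thm:two}]
Fix a small $\delta>0$. After changing $f$ and $g$ by at most $\delta/2$ in $L^1$, we may assume that they are smooth, have mean zero, and satisfy $\|f^*-g^*\|_{L^1}\le\delta$. Choose $A$ with $|f|,|g|\le A/3$, and take $M$ and $\eta$ as in Lemma \ref{lem:freeze}.

A function on $(0,1)$ which is bounded by $A/3$, and whose mean has modulus at most $\delta$, lies within $2\delta$ in $L^1$ of a mean-zero function in $C_c^\infty(0,1)$ bounded by $A$. We call such an approximation, extended periodically, a \emph{profile}. Let $\phi$ be a profile for $f^*$, and put
\[
g_*(x)=\phi(nMx_2),
\]
where the integer $n$ is so large that $\|g_*\|_{H^{-1}}\le\eta$.

By Lemma \ref{lem:damp}, $f\leadsto_\delta f_1$ for a rearrangement $f_1$ of arbitrarily small energy. We may assume that $\|f_1\|_{H^{-1}}\le\eta$. Since $f_1$ is bounded and weakly small, we may also assume that its average over each of the $M$ vertical strips has modulus at most $\delta$.

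Let $\phi_j$ be a profile for the rearrangement of $f_1$ on the $j$th vertical strip. Define $f_2=\phi_j(n'Mx_1)$ on that strip, with $n'$ so large that $\|f_2\|_{H^{-1}}\le\eta$. Lemma \ref{lem:freeze} gives $f_1\leadsto_{C\delta}f_2$.

The function $f_2$ depends only on $x_1$. Its rearrangement on every horizontal strip is therefore $f_2^*$, which is within $2\delta$ of $f^*$. A second application of Lemma \ref{lem:freeze} gives $f_2\leadsto_{C\delta}g_*$.

The same argument leads from $-g$ to $-g_*$, since $2\delta+\delta+2\delta=5\delta$. By \eqref{eq:rules},
\[
f\leadsto_{C\delta}g_*\leadsto_{C\delta}g
\]
with an absolute constant $C$. As $g_*$ is steady, we can wait there for any length of time. So for every large $T$ there is a $C\delta$-solution with $\Omega(0)=f$ and $\Omega(T)=g$. Proposition \ref{prop:shadow} completes the proof, provided $\delta$ is a small enough multiple of $\min(\ve^2,1)$.
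\end{proof}

\subsection{Proof of the main theorem}
\begin{proof}[Proof of Theorem \ref{thm:main}]
For smooth $f\in L^1_0$, let $\mathcal S_tf$ be the solution of \eqref{eq:euler} and let $\Phi^f$ be its flow. If $\omega$ is any Lagrangian solution, then $D\lesssim\|\omega_0-f\|_{L^1}$ in Lemma \ref{lem:stab}. Hence for each integer $m\ge1$ there is $r(f,m)\in(0,1/m]$ such that $\|\omega_0-f\|_{L^1}<r(f,m)$ implies
\begin{equation}\label{eq:ws}
\sup_{|t|\le m}\big(\|\omega(t)-\mathcal S_tf\|_{L^1}+\|X_t-\Phi^f_t\|_{L^1}\big)\le\frac1m .
\end{equation}

Let $(\varphi_j)$ be a sequence which is uniformly dense among the smooth area-preserving diffeomorphisms of $\TT^2$. By \eqref{eq:rearr}, the functions $\varphi_{j\#}\omega_0$ are dense in $\mathcal R(\omega_0)$ for every $\omega_0$. Let $\mathcal O^\pm_{j,n}$ be the union of the open balls $B(f,r(f,m))\subset L^1_0$, taken over all smooth $f$ and integers $m\ge n$ such that
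\[
\|\mathcal S_{\pm m}f-\varphi_{j\#}f\|_{L^1}<1/n .
\]
These sets are open. They are dense by Theorem \ref{thm:two} and time reversal.

Identify $\TT^2$ with $[0,1)^2$. Let $\mathcal V_n$ be the set of $\omega_0$ for which some Lipschitz map $L:\RR\to\RR^2$ satisfies $\|L\circ\omega_0-\mathrm{id}\|_{L^1}<1/n$. It is open. It is also dense, because it contains every mean-zero function taking distinct constant values on the cells of a fine grid. By Baire's theorem,
\[
\mathcal G=\bigcap_{j,n}\big(\mathcal O^+_{j,n}\cap\mathcal O^-_{j,n}\cap\mathcal V_n\big)
\]
is a dense $G_\delta$ set.

Let $\omega_0\in\mathcal G$. It belongs to balls $B(f,r(f,m))$ with arbitrarily large $m$. By \eqref{eq:ws}, any smooth solutions whose data tend to $\omega_0$ form a Cauchy sequence in $C_{\mathrm{loc}}(\RR;L^1)$, and so do their flows. The limiting maps preserve measure. Composition with measure-preserving maps is jointly continuous in $L^1$, so the limit is a Lagrangian solution. It is unique, again by \eqref{eq:ws}.

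For each $j$, $n$ and choice of sign, there is $m\ge n$ with
\[
\|\omega(\pm m)-\varphi_{j\#}\omega_0\|_{L^1}\le3/n .
\]
Thus $\mathcal R(\omega_0)\subset\mathcal L_\pm(\omega_0)$. The reverse inclusion holds because $\mathcal R(\omega_0)$ is closed and contains the orbit.

Finally, fix $j$ and choose $t_k\to\infty$ with $\omega(t_k)\to\varphi_{j\#}\omega_0$. The measure-preserving maps $Z_k=\varphi_j^{-1}\circ X_{t_k}$ satisfy $\omega_0\circ Z_k\to\omega_0$ in $L^1$. Since $\omega_0\in\mathcal V_n$, it follows that
\[
\limsup_k\|Z_k-\mathrm{id}\|_{L^1}\le2/n\qquad\text{for every }n .
\]
Hence $X_{t_k}\to\varphi_j$ in measure. Every measure-preserving map of the square is an $L^1$ limit of smooth area-preserving diffeomorphisms equal to the identity near the boundary \cite{BG}. This gives the last assertion.
\end{proof}

\end{document}
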